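\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\bn}{\mathcal W^{k-1}_{n,d}}
\newcommand{\wbn}{\widetilde{\mathcal W}^{k-1}_{n,d}}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Nonemptiness up to the Brill-Noether curve]{Nonemptiness of Brill-Noether loci\\ up to the Brill-Noether curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a general curve of genus $g$, let $\bn$ be the locus of stable bundles of rank $n\ge2$ and degree $d$ with $k$ sections, and let $\rho$ be its expected dimension. For $g>(n+3)^3$ and $0<d<2n(g-1)$ we show that $\rho\ge0$ implies $\bn\ne\emptyset$, except possibly when $\rho=1$ and $\gcd(n,d,k)>1$. For arbitrary rank, $g\ge65$ and $3\sqrt g\le d/n\le g-3$, we show that $\rho>2(n(g-1)-d)$ suffices. At these slopes the region of nonemptiness in the Brill-Noether map therefore reaches the Brill-Noether curve. For semistable bundles the results hold on every curve. The bundles are obtained from K3 and abelian surfaces.
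\end{abstract}

\maketitle

\section{Introduction}

Higher rank Brill-Noether theory asks how many sections a stable bundle can have. Let $X$ be a smooth complex projective curve of genus $g\ge2$. We write $\bn$ for the locus of stable bundles of rank $n$ and degree $d$ on $X$ with at least $k$ independent sections, and $\wbn$ for its semistable counterpart. The expected dimension of $\bn$ is
$$\rho=\rho^{k-1}_{n,d}=n^2(g-1)+1-k(k-d+n(g-1)).$$
For $n=1$ the classical existence theorem says that $\rho\ge0$ implies nonemptiness. In higher rank, Brambila-Paz, Mercat, Newstead and Ongay \cite{BMNO} proved nonemptiness under piecewise linear conditions on $d/n$ and $k/n$, which are in general much stronger than $\rho\ge0$.

Our first result (Theorem \ref{thmA}) is that the classical statement holds in any given rank once the genus is large.

\medskip
\noindent{\bf (A)} {\it Let $n\ge2$, $g>(n+3)^3$, $0<d<2n(g-1)$ and $\rho\ge0$. Then $\wbn\ne\emptyset$ on every curve of genus $g$. On a general curve $\bn\ne\emptyset$, except possibly when $\rho=1$ and $\gcd(n,d,k)>1$.}
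\medskip

The bound on $g$ is independent of $d$ and $k$. Some such bound is needed, and the exception cannot simply be dropped; see Section 2. Our second result (Corollary \ref{corB}) allows every rank.

\medskip
\noindent{\bf (B)} {\it Let $n\ge2$, $g\ge65$, $3\sqrt g\le d/n\le g-3$ and $\rho>2(n(g-1)-d)$. Then $\wbn\neq\emptyset$ on every curve of genus $g$. On a general curve $\bn$ has a generically smooth component of dimension $\rho$.}
\medskip

The condition on $\rho$ in (B) holds whenever $\rho^{k+1}_{n,d}\ge0$. So, however large the rank, we come within two sections of the number predicted by the Brill-Noether number. In the plane with coordinates $\mu=d/n$ and $\lambda=k/n$ (the {\it BN map}), this gives every rational point below the {\it BN curve} $\rho=1$ in the stated range of slopes.

For (A) we restrict a rigid bundle from a K3 surface of Picard rank three. This gives a criterion (Theorem \ref{thmK3}) which has no hypothesis of large genus and applies down to $\rho=0$. For (B) we restrict a semihomogeneous bundle from an abelian surface of Picard rank two. In both cases the main point is the injectivity of the Petri map, which lets the bundle move to a general curve. We do not settle all triples with $\rho\ge0$ in all genera; Section 6 says what remains.

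Section 2 reviews earlier work and the tools we need. Section 3 contains the K3 construction, and Section 4 deduces (A). Section 5 proves (B). Section 6 compares the results with the known regions of the BN map.

\section{Known results}

Throughout we assume $k\geq 1$ and write
$$t=g-1,\qquad k'=k-d+nt,\qquad\text{so that}\qquad\rho=n^2t+1-kk'.$$
A rational point $(\mu,\lambda)$ is {\it $n$-BN} if $d=n\mu$ and $k=n\lambda$ are integers and $\bn\neq\emptyset$. The BN curve is given by $\widetilde\rho(\mu,\lambda):=t-\lambda(\lambda-\mu+t)=0$.

For $n\geq2$ and $0<d<2n$ the answer is known on every curve \cite{BGN,M1}:
\begin{equation}\label{small}
\bn\ne\emptyset\iff n\le d+(n-k)g\ \text{ and }\ (d,k)\ne(n,n).
\end{equation}
The boundary here is a tangent line to the BN curve. So for fixed $g$ and large $n$ there are empty loci with $\rho>1$. The empty locus with $d=k=n$ has $\rho=1$.

Teixidor \cite{T} and Mercat \cite{M2} obtained the region $T$ given by $\lceil k/n\rceil\lceil k'/n\rceil\le t$, apart from some vertices. The region $BMNO$ of \cite{BMNO} comes from tensoring the bundles in (\ref{small}) with line bundles. Further points have been found using twisted loci and tensor products of higher rank \cite{BN1,BN2}; see also \cite{HHN}. There are partial results in rank two, for instance \cite{LNS}. For $k=n+1$ on a general curve of genus $g\geq 3$, nonemptiness is equivalent to $\rho\ge0$; see \cite[Section 2]{BN2}, which relies on \cite{FaL}. The survey \cite{N} records Mercat's problem of enlarging these regions as far as possible.

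The use of K3 surfaces in Brill-Noether theory goes back to Lazarsfeld \cite{L} and Mukai. Surfaces of higher Picard rank were used to produce bundles on curves in \cite{FO}. Bridgeland stability was brought into the subject in \cite{Ba,BL,FeL}.

We shall use the following standard facts.

\begin{lemma}\label{standard}
{\rm(i)} Suppose that some smooth curve $C$ of genus $g$ carries a stable bundle $E$ and a subspace $V\subset H^0(E)$ for which the Petri map
$$V\otimes H^0(E^*\otimes K_C)\to H^0(\End E\otimes K_C)$$
is injective. Then $(E,V)$ deforms to a general curve of genus $g$.

{\rm(ii)} If $\wbn\neq\emptyset$ on a general curve, the same is true on every curve.

{\rm(iii)} Nonemptiness of $\bn$ is preserved by $(d,k)\mapsto(2nt-d,k')$ and by $(d,k)\mapsto(d+n,k)$.
\end{lemma}

\begin{proof}
In (i), the space of pairs on $C$ is smooth of the expected dimension at $(E,V)$, so the relative space of pairs is smooth over the deformation space of $C$. Part (ii) follows from semistable reduction for bundles and semicontinuity. For (iii), use $E^*\otimes K_X$ and $E(x)$ with $x\in X$.
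\end{proof}

Now let $Y$ be a K3 or abelian surface. Mukai vectors are written $w=(r,D,s)$, with $w^2=D^2-2rs$. For $\Theta=B+i\omega\in\NS(Y)_{\mathbb C}$ put
$$Z_\Theta(w)=D\cdot\Theta-s-r\Theta^2/2.$$
We call $\Theta$ {\it admissible} if $\omega$ is ample and, in the K3 case, no class with $w^2=-2$ and $r>0$ has $Z_\Theta(w)\in\mathbb R_{\le0}$. By the Hodge index theorem such a class would have $|Z_\Theta(w)|\le1$. The following facts are in \cite{Br}, supplemented by \cite{H} for (S2) and \cite{BM} for (S3).

\begin{itemize}
\item[(S1)] An admissible $\Theta$ defines a stability condition $\sigma_\Theta$ with central charge $Z_\Theta$, depending continuously on $\Theta$. Up to the action of $\widetilde{GL}{}_2^+(\mathbb R)$, these are the full numerical stability conditions for which all skyscraper sheaves are stable of the same phase. Tensoring with a line bundle $L$ takes $\sigma_\Theta$ to $\sigma_{\Theta+L}$.

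\item[(S2)] Semistable sheaves have phase in $(-1,1]$. The stable objects of phase $1$ are the skyscraper sheaves and the objects $G[1]$, where $G$ is a $\mu_\omega$-stable bundle of slope $B\cdot\omega$.

\item[(S3)] Stability is open, semistability is closed, and walls are locally finite. Stable objects have $w^2\ge-2$, and $w^2\ge0$ if $Y$ is abelian. On a K3 surface every class with $w^2=-2$ is the class of a $\sigma_\Theta$-semistable object.

\item[(S4)] If $\Theta$ ranges over a compact set on which $\omega^2>0$, only finitely many classes have $w^2\ge-2$ and $|Z_\Theta(w)|$ below a given bound.
\end{itemize}

\section{Bundles from a K3 surface}

Put $m=k-n$ and
$$\Delta=d^2-4tnm=(d-2k)^2+4(\rho-1).$$
Note that $\rho-1=kd-k^2-tnm$. In this section we assume
\begin{equation}\label{hyp}
m>0,\qquad 2k<d\le nt,\qquad\rho\ge0,\qquad\Delta>\max\{d^2/t,\ 2t(\rho+1)\}.
\end{equation}

\begin{defn}\label{obs}
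A triple of positive integers $(a,r,s)$ with $rs=a^2t+1$ {\it obstructs} $(n,d,k)$ if
$$\frac d{2tm}\le\frac ar\le1-\frac d{2tn}$$
and both of the integers
$$h_1=ns+r(k'-n)-a(2nt-d),\qquad h_2=nr+ms-ad$$
are non-negative. When $\rho=0$ we require in addition that $r<2k$ and $(a,r,s)\ne(n,k,k')$.
\end{defn}

We also assume in this section that no triple obstructs $(n,d,k)$, and that $\gcd(n,d,k)=1$ if $\rho=1$.

\subsection*{The surface}
Consider the even lattice with basis $H,\xi,\Gamma$ and
$$H^2=2t,\quad H\xi=d,\quad\xi^2=2nm-2,\quad H\Gamma=0,\quad\xi\Gamma=1,\quad\Gamma^2=-2.$$
For $D=aH+b\xi+l\Gamma$ we have
\begin{equation}\label{hodge}
(DH)^2-2tD^2=b^2\Delta+4t(b^2-bl+l^2).
\end{equation}
The signature is therefore $(1,2)$, and the lattice is the Picard lattice of a K3 surface $Y$ \cite{Mo}. By (\ref{hodge}), the only roots orthogonal to $H$ are $\pm\Gamma$, and no class has $D^2=0$ and $DH=1$. After changing the marking by a sign and by reflections, $H$ is nef and $\Gamma$ is a smooth rational curve. By \cite{SD}, $|H|$ is base point free. Fix a smooth curve $C\in|H|$ disjoint from $\Gamma$. It has genus $g$. The purpose of $\Gamma$ will appear in the proof of Theorem \ref{thmK3}.

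For a Mukai vector $w=(r,D,s)$ with $D$ as above, put $b(w)=b$, $e=DH$ and $\bar w=(r,e,s)\in\mathbb Z^3$. By (\ref{hodge}),
\begin{equation}\label{disc}
\disc w:=e^2-4trs=b^2\Delta+4t\nu,\qquad\nu=\tfrac12w^2+b^2-bl+l^2\in\mathbb Z.
\end{equation}
Call $w$ {\it allowed} if $w\ne0$ and $w^2\ge-2$. For allowed classes:
\begin{itemize}
\item $\nu\ge0$, unless $w=(r,aH,s)$ with $w^2=-2$, in which case $\disc w=-4t$;
\item $\nu\ge2$ if $|b|\ge2$;
\item $\bar w=0$ only if $w=\pm\gamma$, where $\gamma=(0,\Gamma,0)$.
\end{itemize}
We shall work with the three classes of square $-2$
$$v=(n,\xi,m),\qquad v'=(m,-\xi,n),\qquad p=v'\exp(H).$$
They have discriminant $\Delta$, the least possible for an allowed class with $b\ne0$. All our arguments rest on this minimality.

\subsection*{The upper half plane}
For $z=x+iy$ with $y>0$ put
\begin{gather*}
Z_z(w)=Z_{zH}(w)=-(trz^2-ez+s),\\
\ell_w(z)=tr|z|^2-ex+s,\qquad\|w\|_z=|Z_z(w)|/y.
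\end{gather*}
Then
\begin{equation}\label{mass}
\|w\|_z^2=\disc w+\ell_w(z)^2/y^2.
\end{equation}
Thus $\disc$ has signature $(2,1)$ on $\mathbb R^3$, and $Z_z/y$ is the orthogonal projection along a negative line. Sending $z$ to this line identifies the upper half plane with the hyperbolic plane of $\disc$.

If $\disc w>0$, the equation $\ell_w=0$ defines a geodesic $\Sigma_w$, and
$$\|w\|_z=\sqrt{\disc w}\,\cosh\operatorname{dist}(z,\Sigma_w).$$
For $r\ne0$ it is the semicircle with centre $c_w=e/2tr$ and radius $R_w$, where $R_w^2=\disc w/(2tr)^2$. The {\it foot} of $z$ on $\Sigma_w$ is the point of $\Sigma_w$ nearest to $z$. Two independent vectors have $\mathbb R$-dependent charges at $z$ exactly when their span contains the negative line of $z$. Such points, if there are any, form a geodesic perpendicular to $\Sigma_w$ for each positive vector $\bar w$ in the span.

The charge of a class $(r,aH,s)$ of square $-2$ with $r>0$ vanishes at $(a+i/\sqrt t)/r$. We call this point a {\it hole}. Its {\it slit} is the vertical segment from the hole, inclusive, down to the real axis. An allowed class of positive rank has $Z_z(w)\in\mathbb R_{\le0}$ only if it is of this form and $z$ lies on its slit. Away from the holes, $\pm\gamma$ are the only allowed classes of charge zero.

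Here $c_v=d/2tn$ and $c_p=1-d/2tm$. For $c_v<x<c_p$, the numbers $Z_z(p)$ and $Z_z(-v)$ have phases $\phi_z(p)$ and $\phi_z(-v)$ in $(0,1)$.

\begin{lemma}\label{point}
There is a point $z_*$ with $c_v<\operatorname{Re}z_*<c_p$ and $\phi_{z_*}(p)<\phi_{z_*}(-v)$ which has the following properties.

{\rm(a)} For $w=v,p$, consider the path which runs from the top of $\Sigma_w$ along $\Sigma_w$ to the foot of $z_*$, and then along the perpendicular to $z_*$. It meets no slit. Along the respective paths, $\phi_z(-v)$ decreases from $1$ and $\phi_z(p)$ increases from $0$.

{\rm(b)} Suppose that $p-v=\sum w_i$, where the $w_i$ are allowed and $Z_{z_*}(w_i)$ lies in the closed cone spanned by $Z_{z_*}(p)$ and $Z_{z_*}(-v)$. Then some $w_i$ is congruent to $p$ or to $-v$ modulo $\gamma$.
\end{lemma}

\begin{proof}
By (\ref{hyp}), $(d-2k)^2>(2t-4)(\rho-1)$ and $0<d-2k\le(t-2)k$. Hence
$$2tnm(c_p-c_v)=k(d-2k)-2(\rho-1)>0.$$
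Moreover
$$(c_p-c_v)^2=(R_v+R_p)^2-\frac{\rho-1}{tnm}>R_v^2+R_p^2.$$
So $\Sigma_v$ and $\Sigma_p$ cross between their tops if $\rho\ge2$. They touch externally on the real axis if $\rho=1$, and they lie outside each other if $\rho=0$.

Put $u=p+v=(k,mH,k-d+mt)$ and $f=p-v$. Then $\bar u\perp\bar f$ and
$$\disc u=4t(\rho-1),\qquad\disc f=4\Delta-4t(\rho-1)>0.$$
In the strip $c_v<x<c_p$ we have $\phi_z(p)\to0$ and $\phi_z(-v)\to1$ as $y\to\infty$. If $\rho\ge1$ the two phases never agree, since the span of $\bar u$ and $\bar f$ contains no negative line. If $\rho=0$ they agree only on the common perpendicular $\Pi$ of the two semicircles. This meets $\Sigma_f$ at the hole $z_0=(m+i/\sqrt t)/k$ of $u$, which lies in the strip.

We choose $z_*$ on the geodesic $\Sigma_f=\{\ell_v=\ell_p\}$, as follows. If $\rho\ge2$ it is the crossing point. If $\rho=1$ it is sufficiently near the point of contact. If $\rho=0$ it is sufficiently near $z_0$ and outside the semicircle $\Pi$. In each case $\phi_{z_*}(p)<\phi_{z_*}(-v)$.

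\smallskip
(a) Both paths lie in the hyperbolically convex set
$$\Omega=\{c_v\le x\le c_p,\ \ell_v\ge0,\ \ell_p\ge0\}.$$
If a slit meets $\Omega$, then its hole lies in $\Omega$. At the hole $1-a/r+i/(r\sqrt t)$ one has $\ell_v=h_1/r$ and $\ell_p=h_2/r$. So for $\rho\ge1$ our assumption says precisely that $\Omega$ contains no hole.

For $\rho=0$ the paths stay outside $\Pi$, so they miss the slit of $z_0$. We have $\|v\|_{z_0}^2=\|p\|_{z_0}^2=\Delta+t<\frac32\Delta$. Hence $z_0$ is at distance less than $\log2$ from both semicircles, and the paths stay above half the height of $z_0$. They could therefore only meet slits with $r<2k$, and these are excluded by assumption.

Along $\Sigma_w$ the charge $Z_z(w)$ is a real multiple of $i(z-c_w)$. Along a perpendicular semicircle with centre $c$ it is a real multiple of $z-c$. As $x$ increases along the path for $v$ and decreases along the path for $p$, the phases vary as stated.

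\smallskip
(b) All charges and norms are taken at $z_*$. Discard the classes $\pm\gamma$ and write
$$Z(w_i)=\alpha_iZ(p)+\alpha_i'Z(-v),\qquad\theta_i=\alpha_i+\alpha_i'>0,\qquad b_i=b(w_i).$$
Then $\sum\theta_i=2$ and $\sum b_i=-2$. We must find $i$ with $b_i=-1$ and $\bar w_i\in\{\bar p,-\bar v\}$.

Suppose $\rho\ge2$. Then $\|p\|=\|v\|=\sqrt\Delta$. By (\ref{disc}), (\ref{mass}) and the triangle inequality,
$$|b_i|\sqrt\Delta\le\|w_i\|\le\theta_i\sqrt\Delta.$$
Summing over $i$ shows that equality holds throughout. Hence $b_i=-1$, $\theta_i=1$, $\alpha_i\alpha_i'=0$ and $\ell_{w_i}(z_*)=0$. Since $Z$ and $\ell$ together determine $\bar w_i$, we are done.

For $\rho\le1$ we use that $z_*\in\Sigma_f$, which gives
$$\bar w_i=\tfrac12\theta_i\bar f+w_i',\qquad w_i'\perp\bar f,\qquad Z(w_i')=\tfrac12(\alpha_i-\alpha_i')Z(u).$$
In particular $\|w_i'\|\le\frac12\theta_i\|u\|\le\|u\|$. The vectors $w'_i$ lie in a fixed lattice in $\bar f^\perp$, and $\|u\|\to0$ as $z_*$ tends to its limiting position.

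Suppose $\rho=1$. Since $\disc w_i'\le\|u\|^2$ and its possible values are discrete, $\disc w_i'\le0$. So $\disc w_i\le\theta_i^2\Delta$, and $|b_i|\le\theta_i$. Again equality must hold, and we get $b_i=-1$, $\theta_i=1$ and $\disc w_i'=0$. The plane $\bar f^\perp$ has two isotropic lines, spanned by $\bar u$ and by a vector $u^*$. The product $\|u\|\|u^*\|$ is a non-zero constant along $\Sigma_f$, so $w_i'$ cannot be a non-zero multiple of $u^*$. Thus $w_i'=\kappa\bar u$ with $|\kappa|\le\frac12$. Now $w_i+v$ has $b=0$, so it is congruent to $(\kappa+\frac12)u$ modulo $\gamma$. As $\gcd(n,d,k)=1$, the class $u$ is primitive. Hence $\kappa=\pm\frac12$, as required.

Suppose $\rho=0$. By (S4) only finitely many classes can occur for $z_*$ near $z_0$. So we may assume that $Z_{z_0}(w_i')=0$, that is, $w_i'=\kappa_i\bar u$. Here $2\kappa_i=-\langle w_i,u\rangle$ is an integer. Put $\tau_i=\theta_i\sqrt{\Delta+t}$. Then (\ref{disc}) gives
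$$\tau_i^2=b_i^2\Delta+te_i,\qquad e_i=4\nu_i+(2\kappa_i)^2,\qquad\sum\tau_i=2\sqrt{\Delta+t}.$$
If $|b_i|\ge2$, then $\tau_i^2\ge4\Delta+8t$, which is too large. So at least two of the $b_i$ equal $-1$. There are no further terms, because every $\tau_i\ge\sqrt t$ and $2\sqrt\Delta+\sqrt t>2\sqrt{\Delta+t}$. Thus
$$\sqrt{\Delta+te_1}+\sqrt{\Delta+te_2}=2\sqrt{\Delta+t},\qquad 0\le e_1\le e_2.$$
If $e_1=0$, then $2<e_2<4$, which is impossible modulo $4$. Hence $e_1=e_2=1$. It follows that $\theta_i=1$ and $\kappa_i=\pm\frac12$.
\end{proof}

\subsection*{The bundle}
Since $H$ is not ample, we have to perturb. Fix a closed interval $J\subset(\phi_{z_*}(p),\phi_{z_*}(-v))$ of positive length. From now on $\epsilon$ is a small non-zero complex number with $\arg\epsilon\in\pi J$. We write $\sigma(z,\epsilon)$ for $\sigma_\Theta$ with $\Theta=zH+\epsilon\xi$. The imaginary part of $\Theta$ is ample, and $Z_\Theta(\gamma)=\epsilon$. By (S4), all parameters near $(z,0)$ are admissible if $z$ lies on no slit. If $z$ lies only on the slit of $i/\sqrt t$, this is true of those with $B\cdot\omega\ne0$.

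\begin{lemma}\label{nowall}
Let $w=v$ or $w=-v'$. Suppose that the closed geodesic segment from $z$ to its foot on $\Sigma_w$ contains no hole, and that $\arg(-Z_z(w))\notin\pi J$. Then, for admissible parameters near $(z,0)$, every semistable object of class $w$ is stable.
\end{lemma}

\begin{proof}
Otherwise there are strictly semistable objects for a sequence of parameters tending to $(z,0)$. By (S4) we may assume that their Jordan-H\"older factors give a fixed decomposition $w=\sum w_i+j\gamma$. Here $Z_z(w_i)\in\mathbb R_{>0}Z_z(w)$, and there are $|j|$ factors of class $\pm\gamma$, all with the same sign.

Along the segment, the ratios $Z(w_i)/Z(w)$ are real and do not vanish. So at the foot we have $\sum\|w_i\|=\|w\|=\sqrt\Delta$. Some $w_i$ has $b\neq0$, and hence $\|w_i\|\ge\sqrt\Delta$. It is therefore the only $w_i$, and $j\ne0$. Now $(w-j\gamma)^2=-2-2j-2j^2\ge-2$ forces $j=-1$. Thus $Z_\Theta(w)$ is a positive multiple of $-\epsilon$ along the sequence, contrary to the hypothesis.
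\end{proof}

\begin{lemma}\label{bundles}
There are vector bundles $F$ and $M$ on $Y$ of classes $v$ and $v'$, and an exact sequence
$$0\to M\to H^0(F)\otimes\cO_Y\to F\to0.$$
The bundle $F$ is $\mu_H$-semistable and $H^1(F)=H^2(F)=0$. Both $F$ and $M(H)$ are $\sigma(z_*,\epsilon)$-stable for all small $\epsilon$.
\end{lemma}

\begin{proof}
The wedge $\{y>|x|/\sqrt t\}$ is hyperbolically convex, and the only slit meeting it is that of $i/\sqrt t$. Let $w=v$ or $-v'$. The feet on $\Sigma_w$ of the points of the imaginary axis form the arc cut off by the ray from $0$ through the top of $\Sigma_w$. On this arc
$$y/|x|\ge R_w/|c_w|=\sqrt\Delta/d>1/\sqrt t,$$
so the arc lies in the wedge.

Define a path for $w=v$ as follows. Go from $i/(2\sqrt t)$ along the perpendicular to its foot, then along $\Sigma_v$ to the top, and then to $z_*$ as in Lemma \ref{point}(a). For $w=-v'$, go in the same way from $2i/\sqrt t$ to the top of $\Sigma_{v'}=\Sigma_p-1$, and then to $z_*-1$. Up to the top we have $\operatorname{Im}Z_z(w)\ge0$. After it, Lemma \ref{point}(a) keeps the phase of $-Z_z(w)$ outside $J$. So Lemma \ref{nowall} applies at every point of both paths.

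The parameters near each path form a connected admissible set, provided that we impose $B\cdot\omega>0$ near $i/(2\sqrt t)$. By (S3), an object of class $w$ which is semistable for one of these parameters is stable for all of them.

By (S3) there is such an object $F$ of class $v$. Near the top of $\Sigma_v$ there are parameters with $Z_\Theta(v)\in\mathbb R_{>0}$. By (S2), after an even shift $F$ is a bundle, and it is $\mu_\omega$-stable for these parameters. Letting $\epsilon\to0$, we see that $F$ is $\mu_H$-semistable. Hence $H^2(F)=0$ and $h^0(F)\ge\chi(F)=k$.

Let $\mathsf T$ be the spherical twist, which sends $G$ to the cone of $R\Gamma(G)\otimes\cO_Y\to G$. It acts on classes by $(r,D,s)\mapsto(-s,D,-r)$. Take a parameter near $(2i/\sqrt t,0)$ with $B\cdot\omega=0$ and $\arg\epsilon$ in the middle of $\pi J$. For each $x\in Y$, the object $\mathsf T\cO_x=I_x[1]$ is a non-split extension
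$$\cO_x\to I_x[1]\to\cO_Y[1]$$
of stable objects of phase $1$. Move to a nearby $\Theta'$ with $B\cdot\omega<0$. The phase of $\cO_Y[1]$ becomes greater than $1$, so all the $\mathsf T\cO_x$ become stable. We have
$$Z_{\Theta'}\circ\mathsf T=-\tfrac12\Theta'^2\,Z_\Theta,\qquad\Theta=-2\Theta'/\Theta'^2.$$
By (S1), $\mathsf T$ therefore takes $\sigma_\Theta$-stable objects to $\sigma_{\Theta'}$-stable objects.

Since $\Theta'^2$ is close to $-8$, the parameter of $\Theta$ is near $(i/(2\sqrt t),0)$, its $\epsilon$ has argument in $\pi J$, and it has $B\cdot\omega>0$. So $F$ is $\sigma_\Theta$-stable. Hence $\mathsf TF$, which has class $-v'$, is stable along the second path. Applying (S2) near the top of $\Sigma_{v'}$ shows that $\mathsf TF$ is a shift of a bundle $M$. The evaluation map of $F$ has a non-zero kernel, because $k>n$. Therefore $\mathsf TF=M[1]$. This gives the exact sequence and $H^1(F)=0$. Finally $M$ is $\sigma(z_*-1,\epsilon)$-stable, so $M(H)$ is $\sigma(z_*,\epsilon)$-stable.
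\end{proof}

\begin{lemma}\label{vanish}
$\Hom(F,M(H))=0$.
\end{lemma}

\begin{proof}
A non-zero map gives a non-split triangle $M(H)\to Q\to F[1]$. For $\sigma(z_*,\epsilon)$ the outer terms are stable, of phases $\phi_1<\phi_2$ with $J\subset(\phi_1,\phi_2)\subset(0,1)$. The stable factors of $Q$ have phases in $[\phi_1,\phi_2]$. If the phase $\phi_2$ occurred, a stable subobject of $Q$ would map isomorphically to $F[1]$ and split the triangle. The phase $\phi_1$ is excluded dually. So all the phases lie in $(\phi_1,\phi_2)$.

By (S4) the classes of the factors are constant along a sequence $\epsilon\to0$. By Lemma \ref{point}(b), one of them is $p+j\gamma$ or $-v+j\gamma$. Its square is $-2-2j-2j^2$, so $j=0$ or $j=-1$. But $\arg\epsilon\in\pi J$, so $Z_\Theta(p)+j\epsilon$ has phase at most $\phi_1$ and $Z_\Theta(-v)+j\epsilon$ has phase at least $\phi_2$. This is a contradiction.
\end{proof}

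The next lemma follows Bogomolov's proof of the restriction theorem, with (\ref{disc}) in place of the Bogomolov inequality.

\begin{lemma}\label{restrict}
The bundle $E=F|_C$ is stable. Moreover, every subbundle $E'$ of rank $0<n'<n$ satisfies
$$\frac{n'd}n-\deg E'\ge\min\Big\{\frac t2,\ \frac\Delta{4tn^2}-1\Big\}.$$
\end{lemma}

\begin{proof}
Denote the left hand side by $\delta$, and put $n''=n-n'$, $c=c_v$ and $R=R_v$. Let $F'$ be the kernel of $F\to E/E'$, so that $F(-H)\subset F'\subset F$. Refine the Harder-Narasimhan filtration of $F'$ to one with $\mu_H$-stable torsion free quotients. These sheaves are simple, so their classes $w_i$ are allowed. Write $r_i$ for their ranks, $c_i=c_{w_i}$ and $R_i^2=\disc w_i/(2tr_i)^2$, which may be negative. Since $F$ is $\mu_H$-semistable, $y_i=c-c_i$ lies in $[0,1]$. Additivity of $Z_z$ gives
$$\sum r_i\big((z-c_i)^2-R_i^2\big)=n\big((z-c)^2-R^2\big)+2n''(z-c)+n''-\delta/t.$$
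Averaging the values at $z=c$ and $z=c-1$, we find
$$\delta/t=\sum r_i\big(y_i(1-y_i)+R_i^2\big)-nR^2.$$
Some class, say $w_1$, has $b\ne0$. Then $r_1R_1^2\ge n^2R^2/r_1\ge(2n-r_1)R^2$, and so
\begin{equation}\label{gap}
\delta/t\ge r_1y_1(1-y_1)+\sum_{i\ne1}r_i\big(y_i(1-y_i)+R^2+R_i^2\big).
\end{equation}
If there is only one quotient, then $y_1=n''/n$ and $\delta\ge tn'n''/n\ge t/2$.

Otherwise we claim that each bracket in (\ref{gap}) is positive. This is clear unless $w_i=(r_i,aH,s)$ has square $-2$. In that case $c_i=a/r_i$ and $R_i^2=-1/tr_i^2$. If $c_i>0$, then $1/r_i\le c$, and $R^2>c^2/t$ by (\ref{hyp}). If $c_i\le0$, put $\zeta=1+c_i\in[c,1]$. Then $1/r_i\le\zeta$, so the bracket is at least
$$(1+c-\zeta)(\zeta-c)+R^2-\zeta^2/t.$$
This is concave in $\zeta$. It is positive at $\zeta=c$, and at $\zeta=1$ it equals $(d-2k)/2tn>0$. The claim follows, and $\delta>0$. Each bracket is also at least $R^2-1/t$, which gives the stated bound.
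\end{proof}

\begin{thm}\label{thmK3}
Suppose that {\rm(\ref{hyp})} holds, that no triple obstructs $(n,d,k)$, and that $\gcd(n,d,k)=1$ if $\rho=1$. Then $\bn\ne\emptyset$ on a general curve. More precisely, there is a stable bundle which satisfies the inequality of Lemma \ref{restrict} and has a $k$-dimensional space of sections with injective Petri map.
\end{thm}

\begin{proof}
Let $E=F|_C$. The $k$-dimensional space $V=H^0(F)$ injects into $H^0(E)$, since $F(-H)$ is semistable of negative slope. Since $H^0(F^*)=H^1(F^*)=0$, we have $H^0(E^*\otimes K_C)=H^0(F^*(H))$. The Petri map is thus the composite
$$V\otimes H^0(F^*(H))\to H^0(Y,\End F(H))\to H^0(C,\End E\otimes K_C).$$
The first map has kernel $\Hom(F,M(H))=0$. The kernel of the second is spanned by $s_C\cdot\mathrm{id}_F$, where $s_C$ is the equation of $C$.

Now $F^*(H)$ has degree $-1$ on $\Gamma$, so its sections fail to generate it at some point $x\in\Gamma$. Every element in the image of the first map is therefore singular at $x$. But $s_C(x)\ne0$, so $s_C\cdot\mathrm{id}_F$ is not in this image. Hence the Petri map is injective, and Lemma \ref{standard}(i) applies. Stability and the bound on subbundles are open conditions.
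\end{proof}

\section{Nonemptiness in large genus}

We first show that in large genus only one kind of obstructing triple can occur.

\begin{lemma}\label{large}
Let $n\ge2$, $t\ge6(n+2)^2$, $n<k\le k'$ and $0\le\rho\le kn+1$. Then {\rm(\ref{hyp})} holds, and $\Delta\ge2t^2/9$. Any obstructing triple has $ak=nr$.
\end{lemma}

\begin{proof}
From $k^2\le n^2t+1$ we get $1+1/n\le\lambda\le\sqrt{t+1}$. The function $t(\lambda-1)^2/\lambda^3$ is unimodal and exceeds $6$ at both ends of this interval. So $U=tnm/k$ satisfies $U^2>6tkn$ and $U>6k\ge18$. We have $d=U+k+(\rho-1)/k>U$ and $\Delta=d^2-4kU$. Hence $d>6k$, $\Delta>d^2/3$ and
$$\Delta\ge(U-k)^2-2(U+k)/k\ge U^2/2>3tkn\ge2t(\rho+1).$$
This proves (\ref{hyp}). The bound on $\Delta$ follows from $U\ge tn/(n+1)\ge2t/3$.

Let $(a,r,s)$ be an obstructing triple, and put
$$\iota=ak-nr,\qquad T_1=\frac{(r-a)nt}{rk},\qquad T_2=\frac{amt}{rk}.$$
Eliminating $s$, $d$ and $k'$ gives
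\begin{equation}\label{hh}
h_1=\frac nr-\iota(T_1-1)-\frac{(r-a)(\rho-1)}k,\qquad
h_2=\frac mr+\iota(T_2-1)-\frac{a(\rho-1)}k.
\end{equation}
The bounds on $a/r$ in Definition \ref{obs} say that $T_1,T_2\ge d/2k>3$. So $T_j-1\ge\frac23T_j$. Recall that $r<2k$ if $\rho=0$. If $\iota\ge1$, then $h_1\ge0$ gives $t\le\frac32(k+2k/n)$. If $\iota\le-1$, then $h_2\ge0$ gives $t\le\frac32(k+2k/m)$, where $k/m\le n+1$. In either case $t\le\frac32(n+2)\sqrt{t+1}$, which contradicts $t\ge6(n+2)^2$.
\end{proof}

We treat the remaining case by elementary transformations. For line bundles the following construction is due to Mercat \cite{M2}.

\begin{lemma}\label{elem}
Let $G_1,\dots,G_h$ be pairwise non-isomorphic stable bundles on $X$ of the same rank $a$ and the same slope $\mu_0$, and let $j\ge1$. Suppose that every subbundle $G'\subset G_i$ with $0<\rk G'<a$ has $\deg G'\le\mu_0\rk G'-j$. Then, for distinct points $x_1,\dots,x_j$, a general extension
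$$0\to G_1\oplus\dots\oplus G_h\to E\to\cO_{x_1}\oplus\dots\oplus\cO_{x_j}\to0$$
is a stable bundle.
\end{lemma}

\begin{proof}
Put $G=\bigoplus G_i$ and $n=ah$. The extension is given by general vectors $e_l\in G|_{x_l}$. Let $E'\subset E$ be a subbundle of rank $0<n'<n$. Put $G'=E'\cap G$ and $c=n'\mu_0-\deg G'\geq0$. Then $\deg E'=\deg G'+q$, where $q$ is the number of the $e_l$ lying in $G'$. We must show that $q-c<jn'/n$.

Filter $G'$ by its intersections with $G_1\oplus\dots\oplus G_i$. If some graded piece has rank different from $0$ and $a$, then $c\ge j$ and we are done. Otherwise $G'$ projects isomorphically onto a subsheaf of colength $c$ in a partial sum $G_I$. Let $Q$ be the torsion quotient and $G_{I'}$ the complementary sum. If $c=0$, then $G'=G_I$, because $\Hom(G_I,G_{I'})=0$. In that case $q=0$.

Suppose $c>0$. The quotients $G_I\to Q$ form an irreducible variety of dimension $cn'$. Given the quotient, $G'$ is determined by its projection to $G_{I'}$, which is an element of
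$$\ker\big(\Ext^1(Q,G_{I'})\to\Ext^1(G_I,G_{I'})\big).$$
This kernel has dimension at most $c(n-n')$. For general $Q$ the dimension is smaller, since the Serre dual map is a general evaluation of the non-zero space $\Hom(G_{I'},G_I\otimes K_X)$. So these subbundles $G'$ depend on fewer than $cn$ parameters. As the $e_l$ are general, $q(n-n')<cn$. Hence $q-c<qn'/n\le jn'/n$.
\end{proof}

\begin{thm}[Assertion (A)]\label{thmA}
Let $n\ge2$, $g>(n+3)^3$, $0<d<2n(g-1)$ and $\rho\ge0$. Then $\wbn\ne\emptyset$ on every curve of genus $g$. On a general curve $\bn\ne\emptyset$, except possibly when $\rho=1$ and $\gcd(n,d,k)>1$.
\end{thm}

\begin{proof}
We only use the inequalities $t\ge6(n+2)^2$ and $t\ge n^2(n+2)$. It is enough to prove the second assertion. Indeed, if $\rho=1$ and $l=\gcd(n,d,k)$, the triple $(n/l,d/l,k/l)$ also has $\rho=1$. We can then take a direct sum of $l$ bundles of that type, using the classical theorem if $l=n$. Lemma \ref{standard}(ii) passes to arbitrary curves.

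By Serre duality we may assume that $1\le k\le k'$. If $k<n$, then (\ref{small}) covers $0<d\le n$, and Lemma \ref{standard}(iii) covers larger $d$. If $k=n$, then $\rho=1+n(d-n)$, so $d>n$. In that case apply Lemma \ref{elem} to $n$ distinct line bundles $\cO(x)$, with $j=d-n$.

Now let $k>n$. Lowering $d$ by $n$ lowers $\rho$ by $kn$. Doing so as long as $\rho\ge kn+2$, we may assume that $\rho\le kn+1$, without creating a case with $\rho=1$. If no triple obstructs, Lemma \ref{large} and Theorem \ref{thmK3} finish the proof.

So let $(a,r,s)$ obstruct. Since $ak=nr$ and $\gcd(a,r)=1$, we can write
$$n=ah,\qquad k=rh,\qquad k'=sh-j,\qquad\rho-1=h(rj-h).$$
If $\rho=0$, then $h=1$ and $j=0$, which Definition \ref{obs} excludes. Thus $\rho\ge1$ and $j\ge1$. By (\ref{hh}), $h_1=h-(r-a)j$ and $h_2=h-aj$. Hence
$$j\le n/a^2,\qquad r\le a+h\le n+1.$$
In particular $r^2\le t$, so $r\le s$.

Put $d_0=at+r-s$, so that $d=hd_0+j$. The triple $(a,d_0,r)$ has Brill-Noether number $0$. We claim that a general curve carries a stable bundle $G$ of rank $a$ and degree $d_0$, with $h^0(G)\ge r$, which satisfies the condition on subbundles in Lemma \ref{elem}. For $a=1$ this is the classical existence theorem. For $a\ge2$, Lemma \ref{large} applies to $(a,d_0,r)$, and we have just seen that such a triple with $\rho=0$ is not obstructed. So Theorem \ref{thmK3} provides $G$. The bound in Lemma \ref{restrict} is at least $\min\{t/2,\ t/(18a^2)-1\}$. This is at least $j$, because $t\ge36n$.

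We need $h$ non-isomorphic bundles of this kind. Take $G$ on the geometric generic curve of genus $g$, and let $G_1,\dots,G_N$ be its distinct Galois conjugates over the function field of $\mathcal M_g$. They all have the properties just listed. The product of their determinants is a rational point of the Picard scheme of the generic curve. By the strong Franchetta theorem \cite{Me,S}, every such point is a multiple of the canonical class. So $t$ divides $Nd_0$. Since $rd_0\equiv r^2-1\pmod t$, we obtain
$$N\ge\frac t{r^2-1}\ge\frac t{n(n+2)}\ge n\ge h.$$
Lemma \ref{elem} now gives a stable bundle of rank $n$ and degree $d$ with at least $rh=k$ sections. It exists on the geometric generic curve, and hence on a general curve.
\end{proof}

\begin{rem}
The cubic bound was used only to count conjugates. In that case $\gcd(n,k)=h\ge\sqrt n$. So $g>6(n+2)^2$ is enough whenever $\gcd(n,k)^2<n$, for example when $n$ and $k$ are coprime.
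\end{rem}

\section{The region below the BN curve in the $(\mu,\lambda)$-plane}

We now allow the rank to be large compared with the genus, and we work on an abelian surface $A$. Following Pareschi \cite{P} (see also \cite{AP}), we reduce a multiplication map to an evaluation map at the origin. We study the latter through the walls for the ideal sheaf $I_0$, as in \cite{LR,R,YY}.

Recall from \cite{Mu1,YY} that every primitive isotropic Mukai vector of positive rank is the class of a simple semihomogeneous bundle $F$. Such a bundle is the direct image of a line bundle under an isogeny, and $\End F$ is a sum of distinct elements of $\operatorname{Pic}^0A$. Semihomogeneous bundles are $\sigma_\Theta$-semistable for every $\Theta$.

\begin{lemma}\label{ellipse}
Let $G$ be a semihomogeneous bundle on $A$. Suppose that $\eta=c_1(G)/\rk G$ is ample and that $N=\eta^2/2<1$. If $H^0(G\otimes I_0)\ne0$, there is a non-zero class $D=\theta\eta+D^\perp\in\NS(A)$, with $D^\perp\cdot\eta=0$, such that
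$$(1-N)^2\theta^2-2(D^\perp)^2\le1.$$
\end{lemma}

\begin{proof}
Fix $\beta$ with $1<\beta<N^{-1/2}$, and take $\Theta=z\eta$ with $z=-\beta+iy$. The class of $I_0$ is $w=(1,0,-1)$, and
$$Z(G^*)=-N(z+1)^2\rk G,\qquad Z(w)=1-Nz^2.$$
As $y\to0$ the phases of these numbers tend to $1$ and $0$. There is a non-zero map $G^*\to I_0$, so $I_0$ is not semistable for small $y$. It is stable for large $y$ \cite[Section 14]{Br}. Hence it is strictly semistable for some $y$.

The classes $w_i$ of its stable factors have $\langle w_i,w_j\rangle\ge0$. They lie in the real hyperplane $Z^{-1}(\mathbb RZ(w))$, in which $w^\perp$ is negative definite. So $\langle w,w_i\rangle>0$. Since $w^2=2$, it follows that $\langle w,w_1\rangle=1$, and then $w_1^2=0$ by the Hodge index theorem. That is, $w_1=(r,-D,r-1)$ with $D^2=2r(r-1)$.

The condition that $Z(w_1)/Z(w)$ is real reads $\theta(1+N|z|^2)=(2r-1)\beta$. In particular $D\ne0$, and
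$$-2(D^\perp)^2=4N\theta^2-(2r-1)^2+1\le1-\theta^2(1-N\beta^2)^2/\beta^2.$$
Only finitely many classes $D$ satisfy this for $\beta$ near $1$, so we may let $\beta\to1$.
\end{proof}

\begin{thm}\label{thmAb}
Let $0<d<nt$ and $\rho>2(nt-d)$, and suppose that
$$\Delta':=d^2-4tnk\ \ge\ \max\Big\{2t,\ \frac{n^4t^2}{(nt-d)^2}\Big\}.$$
Then on a general curve $\bn$ has a generically smooth component of dimension $\rho$.
\end{thm}

\begin{proof}
By \cite{Mo} there is an abelian surface $A$ with $\NS(A)=\mathbb ZH\oplus\mathbb Z\xi$, where $H$ is ample and
$$H^2=2t,\qquad H\xi=d,\qquad\xi^2=2nk.$$
If $b(D)$ denotes the coefficient of $\xi$ in $D$, then
\begin{equation}\label{abhodge}
(DH)^2-2tD^2=b(D)^2\Delta'.
\end{equation}
So $A$ contains no elliptic curve of degree $1$. The hypotheses give $\mu(t-\mu)>t$, so $t>4$. Hence every line bundle $L$ of class $H$ is base point free. The classes $\xi$ and $\xi'=nH-\xi$ are ample, and $\xi'^2=2nk'$.

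Let $F$ be a simple semihomogeneous bundle of class $(n,\xi,k)$. For a smooth curve $C\in|L|$ put $E=F|_C$. On an \'etale cover, $E$ is a sum of line bundles of equal degree, so $E$ is polystable. It is simple, because $\operatorname{Pic}^0A\to\operatorname{Pic}^0C$ is injective. So $E$ is stable. As $\xi$ and $\xi'$ are ample,
$$H^0(E)=H^0(F),\qquad H^0(E^*\otimes K_C)=H^0(F^*\otimes L),$$
and these spaces have dimensions $k$ and $k'$.

We claim that for every $L$ the multiplication map
\begin{equation}\label{mult}
H^0(F)\otimes H^0(F^*\otimes L)\to H^0(\End F\otimes L)
\end{equation}
is injective. Let $G$ be the direct image of $F\boxtimes(F^*\otimes L)$ under the difference map $A\times A\to A$. The higher direct images vanish, and (\ref{mult}) is the evaluation map $H^0(G)\to G|_0$. By Grothendieck-Riemann-Roch,
$$\operatorname{ch}G=(n^2t,\ k\xi'+k'\xi,\ kk').$$
The bundle $G$ is semihomogeneous. Indeed, let $\varphi_\xi,\varphi_{\xi'}:A\to\operatorname{Pic}^0A$ be the usual isogenies. If $\varphi_\xi(x)+\varphi_{\xi'}(x')=0$, then translating $G$ by $n(x-x')$ amounts to tensoring it with $\varphi_\xi(x)$. These points $n(x-x')$ cover $A$, since $\varphi_\xi+\varphi_{\xi'}$ is an isogeny.

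In the notation of Lemma \ref{ellipse},
$$N=\frac{kk'}{n^2t},\qquad1-N=\frac{\rho-1}{n^2t},\qquad b(\eta)=\frac{k'-k}{n^2t},$$
where $k'-k=nt-d$. Suppose that (\ref{mult}) has a kernel, and let $D$ be the class given by that lemma. Choose $\eta_1\in\NS(A)_{\mathbb R}$ orthogonal to $\eta$ with $\eta_1^2=-1$. The linear form $b$ has square $-2t/\Delta'$ for the dual pairing. Therefore
$$\frac{b(\eta_1)^2}2=\frac t{\Delta'}+\frac{b(\eta)^2}{4N}=\frac t{\Delta'}+\frac{(k'-k)^2}{4n^2tkk'}<\frac12+\frac14.$$
By the Cauchy-Schwarz inequality,
$$b(D)^2\le\frac{b(\eta)^2}{(1-N)^2}+\frac{b(\eta_1)^2}2<\Big(\frac{k'-k}{\rho-1}\Big)^2+\frac34\le1.$$
So $b(D)=0$, and $D$ is a non-zero multiple of $H$. Applying (\ref{abhodge}) to $\eta$, we get
$$-2(D^\perp)^2\ge-2(H^\perp)^2=\frac{b(\eta)^2\Delta'}N>\frac{(nt-d)^2\Delta'}{n^4t^2}\ge1.$$
This contradicts Lemma \ref{ellipse} and proves the claim.

As in Theorem \ref{thmK3}, the Petri map of $E$ is now injective unless $s_C\cdot\mathrm{id}_F$ lies in the image of (\ref{mult}). Suppose that this happens for general $L$ and general $C\in|L|$. Fix $L_0$ of class $H$ and apply the Fourier-Mukai transform to the maps
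$$H^0(F)\otimes F^*\otimes L_0\longrightarrow\End F\otimes L_0\longleftarrow L_0.$$
By the claim, the first becomes the inclusion of a subbundle. By our supposition, the transform of the second factors through this subbundle. The transform is an equivalence \cite{Mu2}, so $\mathrm{id}_F$ factors through $H^0(F)\otimes\cO_A$. This is absurd, since $c_1(F)\ne0$. So the Petri map is injective for general $L$ and $C$, and Lemma \ref{standard}(i) applies with $V=H^0(E)$.
\end{proof}

\begin{cor}[Assertion (B)]\label{corB}
Let $n\ge2$, $g\ge65$, $3\sqrt g\le d/n\le g-3$ and $\rho>2(nt-d)$. Then $\wbn\ne\emptyset$ on every curve of genus $g$. On a general curve $\bn$ has a generically smooth component of dimension $\rho$.
\end{cor}

\begin{proof}
Put $e=t-\mu\ge2$. Since $\lambda(\lambda+e)\le t$, we have $\lambda<\min\{t/e,\sqrt t\}$. By Theorem \ref{thmAb} and Lemma \ref{standard}(ii), it is enough to show that
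$$\mu^2-4t\lambda\ge\max\{t/2,\ t^2/e^2\}.$$
If $e\ge t/2$, then $\lambda<2$ and the left hand side exceeds $t$, which suffices. Otherwise write the inequality as
$$(1-e/t)^2\ge4\lambda/t+\max\{1/2t,\ 1/e^2\}.$$
For $2\le e\le\sqrt t$, the left hand side is at least $49/64$ and the right hand side is at most $3/4$. For $\sqrt t\le e\le t/2$, the right hand side is at most $9/(2e)$. The function $e(1-e/t)^2$ is unimodal and exceeds $6$ at both ends of this interval.
\end{proof}

\begin{cor}\label{map}
Let $X$ be a general curve of genus $g\ge65$. Let $(\mu,\lambda)$ be a rational point with $3\sqrt g\le\mu\le g-3$, $\lambda>0$ and $\widetilde\rho(\mu,\lambda)>0$. Then $(\mu,\lambda)$ and its Serre dual are $n$-BN for every $n\geq2$ such that $n\mu$ and $n\lambda$ are integers and
$$n\ge2(g-1-\mu)/\widetilde\rho(\mu,\lambda).$$
\end{cor}

\begin{proof}
We have $\rho=n^2\widetilde\rho(\mu,\lambda)+1>2(nt-d)$.
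\end{proof}

\section{Comparison with the regions $T$ and $BMNO$}

The regions $T$ and $BMNO$ are polygons lying on or below the BN curve, so they touch it in at most finitely many points. The region of Corollary \ref{map} has the BN curve itself as its upper boundary. Together with its Serre dual it accounts for all slopes in $(0,2g-2)$ outside intervals of total length $6\sqrt g+4$.

\begin{exa}
Let $g=217$, $n=3$ and $k=5$. Then $\rho=5d-1320$, and Theorem \ref{thmA} gives stable bundles on a general curve from $d=264$ on. The region $T$ begins at $d=329$, and $BMNO$ at $d=331$.
\end{exa}

\begin{exa}
Let $g=101$ and $\mu=40$. At this slope $T$ reaches $\lambda=1$, and $BMNO$ does not go beyond $\lambda=1+1/101$. Corollary \ref{map} gives every positive rational $\lambda<\sqrt{1000}-30=1.62\ldots$
\end{exa}

\begin{rem}
The constructions of \cite{BMNO} and \cite{M2} give stable bundles on every curve. Ours do so when $\gcd(n,d)=1$. Otherwise, on a special curve, we obtain only semistable bundles.
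\end{rem}

\begin{rem}
The natural complete statement would be the following: for a general curve of any genus, and for $2k\le d\le n(g-1)$, the locus $\bn$ is non-empty whenever $\rho\ge0$, with the exception made in (A). We have not proved this. Our results leave it open when $g\le(n+3)^3$ and neither Theorem \ref{thmK3} nor Theorem \ref{thmAb} applies. For $g\ge65$, each such case has $\mu<3\sqrt g$, or $\mu>g-3$, or $\rho\le2(n(g-1)-d)$.
\end{rem}

\end{document}
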